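\documentclass[11pt]{article}
\usepackage{amsthm,amsfonts,amssymb,amsmath}
\usepackage[text={6.75in,9.5in},centering,letterpaper]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\def\Re{\mathop\mathrm{Re}\nolimits}
\def\Im{\mathop\mathrm{Im}\nolimits}
\def\Rg{\mathop\mathrm{Rg}\nolimits}
\newcommand{\rmO}{\mathrm{O}}
\newcommand{\rmo}{\mathrm{o}}
\newcommand{\rmd}{\mathrm{d}}
\newcommand{\rme}{\mathrm{e}}
\newcommand{\rmi}{\mathrm{i}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\eps}{\varepsilon}
\newcommand{\uwt}{u_\mathrm{wt}}
\newcommand{\fp}{\mathfrak{p}}
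\newcommand{\fq}{\mathfrak{q}}

\begin{document}

\title{Existence and spectral stability of spiral waves\\ generated by source defects}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct Archimedean spiral waves of planar reaction-diffusion systems from source defects and decide their spectral stability. The starting point is a standing straight interface between a stable rest state and a wave train that the interface emits obliquely. We prove that a spectrally stable interface of this kind closes up into an $m$-armed spiral for every large $m$, and that the sign of one coefficient decides whether these spirals are all stable or all unstable. The system need not have a gauge symmetry or be close to a Hopf bifurcation. For equal diffusivities, the hypotheses reduce to conditions on a source in one space dimension. We verify them for a cubic-quintic Ginzburg--Landau equation and obtain an open set of reaction-diffusion systems, each of which has infinitely many spectrally stable spiral waves.
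\end{abstract}

\section{Introduction}

Sources are defects that emit wave trains and thereby impose a wavenumber on the medium around them. On the line, Beck, Nguyen, Sandstede, and Zumbrun \cite{BNSZ} proved that spectrally stable sources are nonlinearly stable. Much of the interest in sources comes from their planar counterpart, the spiral wave, which organizes the dynamics of many chemical and biological media. The general theory of spiral waves \cite{SS23} takes their existence as a hypothesis, and their spectral stability is usually checked numerically. In this paper, we deduce both properties from those of a source defect.

\subsection*{Line sources and spiral waves}

We consider
\begin{equation}\label{e:rd}
u_t=D\Delta u+f(u),\qquad z=(z_1,z_2)\in\R^2,\quad u\in\R^N,
\end{equation}
where $D$ is diagonal with positive entries and $f$ is smooth. A wave train is a solution $\uwt(kz_1-\omega t)$ with a $2\pi$-periodic profile. A \emph{standing line source} of a system $(D_*,f_*)$ is a solution $u=U_*(z_1,\eta_*z_2-\omega_*t)$ whose profile $U_*(x,\tau)$ is $2\pi$-periodic in $\tau$ and satisfies
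\[
U_*(x,\tau)\to0\quad(x\to-\infty),\qquad
U_*(x,\tau)-\uwt^*(K_*x+\tau)\to0\quad(x\to\infty).
\]
Here $u=0$ is a stable rest state, and $\uwt^*$ is a stable wave train with wave vector $(K_*,\eta_*)$ whose group velocity points away from the interface. We call $\eta_*$ the tangential wavenumber. For $\eta_*=0$, this is a source of the one-dimensional system in the sense of \cite{SS04,BNSZ}, except that it emits to one side only.

Let $(r,\varphi)$ be polar coordinates. As in \cite{SS23,ABS}, an \emph{$m$-armed Archimedean spiral wave} is a bounded solution that depends only on $r$ and $m\varphi-\omega t$ and approaches $\uwt(\Theta(r)+m\varphi-\omega t)$ as $r\to\infty$, where $\Theta'(r)$ tends to the wavenumber $k$ of the wave train.

\subsection*{Stability of spiral waves}

The following heuristic picture explains our results. A line source with tangential wavenumber $\eta$ near $\eta_*$ should move with a normal speed $c\approx c_*'\,(\eta^2-\eta_*^2)$ and have frequency $\omega\approx\omega_*+\omega_*'\,(\eta^2-\eta_*^2)$. The coefficients $c_*'$ and $\omega_*'$ are defined in \eqref{e:coeff} below. Bend the source into a circle of radius $R$ that encloses the rest state and carries $m$ periods. Then $\eta=m/R$, so the circle is at rest when $R\approx m/\eta_*$, and its radius is stable when $c_*'>0$. Stability of its shape is less clear. To leading order, \emph{every} closed curve of length $2\pi m/\eta_*$ is at rest, so there are many eigenvalues of size $R^{-2}$ whose signs must be found.

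We use the planar version of the notion of stability in \cite{BNSZ}. For a spiral wave $u$, let $\Phi$ be the time-$2\pi/|\omega|$ map of $v_t=D\Delta v+f'(u)v$ on
\[
Y_a:=\big\{v\in C(\R^2):\ \rme^{-a|z|}v\text{ is bounded}\big\}.
\]
We call $u$ \emph{spectrally stable} if two conditions hold. First, its asymptotic wave train is diffusively stable and has positive group velocity, as in Hypothesis~\ref{h:ff}. Second, for some $a>0$, the spectrum of $\Phi$ is contained in a disk $\{|\cdot|\le\varrho\}$ with $\varrho<1$, apart from the multiplier $1$, whose generalized eigenspace is spanned by $u_{z_1}$, $u_{z_2}$, and $u_t$. Every solution of the linearized equation then converges exponentially in $Y_a$ to a combination of these three modes.

\subsection*{Main results}

The hypotheses are stated in \S\ref{s:hyp}. They say that the rest state, the wave train, and the line source are spectrally stable.

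\begin{theorem}[Existence]\label{t:ex}
Assume that $(D_*,f_*)$ has a standing line source with $\eta_*>0$ that satisfies Hypotheses~\ref{h:ff}--\ref{h:ss}, and that $c_*'\neq0$. There are $\delta_0,a,C>0$ such that, whenever
\[
\delta:=\frac1m+|D-D_*|+\|f-f_*\|_{C^4}\le\delta_0,\qquad m\in\mathbb N,
\]
equation \eqref{e:rd} has an $m$-armed Archimedean spiral wave $u=U(r-R,m\varphi-\omega t)$. It satisfies
\[
\Big|\frac mR-\eta_*\Big|+|\omega-\omega_*|+\sup_{x\ge-R,\,\tau}|U(x,\tau)-U_*(x,\tau+\Psi(x))|\le C\delta
\]
for a phase $\Psi$ with $\Psi(0)=0$ and $|\Psi'(x)|\le C(\delta+|x|/R)$. If $\uwt$ is the wave train of $(D,f)$ near $\uwt^*$ with frequency $\omega$, and $k$ is its wavenumber, then there is a function $\Theta$ with
\begin{equation}\label{e:arch}
|U(r-R,\tau)-\uwt(\Theta(r)+\tau)|+\Big|\Theta'(r)-\sqrt{k^2-m^2/r^2}\Big|\le C\big(\rme^{-a(r-R)}+r^{-1}\big),\qquad r\ge R.
\end{equation}
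\end{theorem}

\begin{theorem}[Stability]\label{t:st}
After decreasing $\delta_0$, the spiral waves of Theorem~\ref{t:ex} have the following properties, where $\beta:=2\eta_*^2c_*'$.
\begin{enumerate}
\item[(i)] If $c_*'<0$, they are unstable: each has a positive Floquet exponent $(|\beta|+\rmo(1))/R$.
\item[(ii)] If $c_*'>0$ and Hypothesis~\ref{h:lw} holds, they are spectrally stable. For each fixed $n\in\Z$, the two Floquet exponents near zero with azimuthal wavenumber $n$ are
\begin{equation}\label{e:exp}
-\frac{d_1(n^2-1)}{R^2}\,\frac{\rmi sn}{\beta+\rmi sn}+\rmo(R^{-2})
\qquad\text{and}\qquad-\frac{\beta+\rmi sn}{R}+\rmo(R^{-1})
\end{equation}
as $\delta\to0$, where $d_1>0$ and $s\neq0$ are the constants of the line source defined after Hypothesis~\ref{h:lw}.
\end{enumerate}
\end{theorem}

For equal diffusivities, it is enough to know a source on the line. Given a smooth family $f_\mu$ with $f_0=f_*$, we denote by $c_\mu$ the derivative of the speed of the source with respect to $\mu$; see \eqref{e:coeff}.

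\begin{theorem}[One-dimensional criterion]\label{t:1d}
Let $D=I$. Assume that $f_0$ has a standing source with $\eta_*=0$ that satisfies Hypotheses~\ref{h:ff}--\ref{h:ss}, which are then conditions on the one-dimensional system. Assume also that $c_*'$, $\omega_*'$, and $c_\mu$ are nonzero. For each sufficiently small $\mu$ with $\mu c_\mu c_*'<0$, the system with kinetics $f_\mu$ has a standing line source with $\eta^2=-\mu c_\mu/c_*'+\rmo(\mu)$ that satisfies Hypotheses~\ref{h:ff}--\ref{h:lw}. It therefore has $m$-armed spiral waves for all large $m$. They are spectrally stable if $c_*'>0$ and unstable if $c_*'<0$.
\end{theorem}

The last result has no spectral assumptions. It concerns the cubic-quintic Ginzburg--Landau equation
\begin{equation}\label{e:cgl}
A_t=\Delta A+\mu A+(4+2\rmi\gamma)|A|^2A-3|A|^4A,\qquad A\in\C\cong\R^2.
\end{equation}

\begin{corollary}\label{c:gl}
Fix a sufficiently small $\gamma>0$, and then fix $\mu>\gamma^2-1$ sufficiently close to $\gamma^2-1$. There are $m_0$ and a neighborhood of \eqref{e:cgl} in the space of pairs $(D,f)$, with the $C^4$-topology for $f$, such that every system in this neighborhood has a spectrally stable $m$-armed Archimedean spiral wave for every $m\ge m_0$.
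\end{corollary}

These results concern spectral and linear stability, and spirals with many arms. We do not prove nonlinear stability, and we do not treat small $m$.

\subsection*{Comparison with other results, and outline of the proofs}

The classical constructions of spiral waves on the plane are for gauge-invariant systems \cite{Gr,KH,Ha,ABS}, where the profile solves an ordinary differential equation, and for systems near a Hopf bifurcation \cite{Sc}; see \cite{Dai} for disks and spheres. Sandstede and Scheel \cite{SS23} describe the robustness, the essential spectrum, and the eigenfunctions of a given spiral in a general system. Their theory leaves open whether a spiral has unstable eigenvalues. Formal analyses predict that multi-armed spirals are unstable in $\lambda$-$\omega$ systems with small twist \cite{Ha} and in weakly excitable media in the large-core limit \cite{HK}. Corollary~\ref{c:gl} shows that this is not a general rule.

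Building large rings from planar fronts is a familiar idea; see \cite{BCDL} for a recent instance, and \cite{PW} for stable vortices of high charge in cubic-quintic Schr\"odinger equations. The explicit fronts of \eqref{e:cgl} are due to van Saarloos and Hohenberg \cite{vSH}. One-sided sources also occur as pattern-forming fronts \cite{ACR}. The use of growing weights to stabilize outgoing waves comes from \cite{SS04,SS23,BNSZ}, and our bordered systems are Grushin problems \cite{SZ}.

Two difficulties shape the proofs. The first is uniformity in $m$. The waves turn from oblique to radial as they travel outward, their phase relative to the line source is unbounded, and the profile equation loses its ellipticity in $\tau$ as $r\to\infty$. In \S\ref{s:lin}, we regard all profiles as time-periodic functions on the plane, where parabolic estimates are uniform, and obtain linear estimates from Liouville theorems. In \S\ref{s:ex}, we construct the spirals by a fixed-point argument in which the local wavenumber is an unknown.

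The second difficulty is the sign of the eigenvalues of size $R^{-2}$. A direct computation would require expanding the spiral and its eigenfunctions to several orders in $\eps=1/R$. In \S\ref{s:st}, we instead reduce the eigenvalue problem to an equation $\lambda^2+\fp(\nu)\lambda+\fq(\nu)=0$ that is analytic in $\nu=\rmi n\eps$. Rotations and translations force $\fq$ to vanish at $n=0,\pm1$, up to exponentially small errors. Hence $\fq(\nu)\approx\nu(\nu^2+\eps^2)g(\nu)$, and Cauchy's formula shows that $g$ converges to a function determined by the straight source. This gives \eqref{e:exp} without any expansion of the spiral. Theorem~\ref{t:1d} and Corollary~\ref{c:gl} are proved in \S\ref{s:1d}.

\paragraph{Notation:} We write $\T=\R/2\pi\Z$ and $\langle\cdot,\cdot\rangle$ for the scalar product of $L^2(\T)$. Norms of $f-f_*$ are taken on a fixed large ball. The letter $\chi$ denotes a smooth cut-off function that vanishes on $(-\infty,0]$ and equals one on $[1,\infty)$. Constants $C$ depend only on the source $U_*$ and its system.

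\section{Hypotheses}\label{s:hyp}

Let $\uwt^*(\theta)$ have minimal period $2\pi$ and solve $k_*^2D_*u''+\omega_*u'+f_*(u)=0$, where $k_*>0$ and $\omega_*\neq0$. Its Bloch operators on $L^2(\T)$ are
\[
\mathcal L(\xi):=D_*\big((k_*\partial_\theta+\rmi\xi_1)^2-\xi_2^2\big)+\omega_*\partial_\theta+f_*'(\uwt^*).
\]
Replacing $\xi_1$ by $\xi_1+k_*$ shifts the spectrum by $-\rmi\omega_*$.

\begin{hypothesis}\label{h:ff}
\begin{enumerate}
\item[(i)] We have $f_*(0)=0$, and the eigenvalues of $f_*'(0)-|\xi|^2D_*$ have negative real part for all $\xi\in\R^2$.
\item[(ii)] There is $d>0$ such that the spectrum of $\mathcal L(\xi)$ lies in $\Re\lambda\le-d|\xi|^2$ for all $\xi\in\R^2$ with $|\xi_1|\le k_*/2$. The only spectrum of $\mathcal L(0)$ on $\rmi\R$ is an algebraically simple eigenvalue $\lambda=0$.
\item[(iii)] The continuation $\lambda_\mathrm{wt}(\xi)=-\rmi c_\mathrm{g}\xi_1+\rmO(|\xi|^2)$ of this eigenvalue has group velocity $c_\mathrm{g}>0$.
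\end{enumerate}
\end{hypothesis}

Since $c_\mathrm{g}\neq0$, the function $D_*(\uwt^*)''$ is not in the range of $\mathcal L(0)$. Consequently,
\begin{equation}\label{e:wtmap}
(W,k^2)\longmapsto k^2DW''+\omega W'+f(W),\qquad \langle W-\uwt^*,(\uwt^*)'\rangle=0,
\end{equation}
is a local diffeomorphism onto a neighborhood of zero in $C^0(\T)$, uniformly for $(D,f,\omega)$ near $(D_*,f_*,\omega_*)$. Its zero is the wave train $(\uwt,k)$ in Theorem~\ref{t:ex}. Hypothesis~\ref{h:ff} is an open condition, so it holds for this wave train as well.

\begin{hypothesis}\label{h:so}
There are $\eta_*\in[0,k_*)$ and a solution $U_*$ on $\R\times\T$ of
\[
D_*(U_{xx}+\eta_*^2U_{\tau\tau})+\omega_*U_\tau+f_*(U)=0
\]
that converges exponentially to $0$ as $x\to-\infty$ and to $\uwt^*(K_*x+\tau)$ as $x\to\infty$, where $K_*=(k_*^2-\eta_*^2)^{1/2}$.
\end{hypothesis}

All derivatives then converge exponentially by parabolic regularity. After a translation, we may assume that $\|\partial_\tau U_*(x,\cdot)\|_{L^2}$ is bounded below for $x\ge-1$. Perturbations with transverse wavenumber $\xi\in\R$ are governed by
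\[
L_{*,\xi}:=D_*\big(\partial_x^2+(\eta_*\partial_\tau+\rmi\xi)^2\big)+\omega_*\partial_\tau+f_*'(U_*),\qquad L_*:=L_{*,0}.
\]
We pose these operators on functions that are bounded by a multiple of $\rho_+(x):=\rme^{a\max(x,0)}$. The precise spaces are introduced in \S\ref{s:spaces}.

\begin{hypothesis}\label{h:ss}
The following holds for all sufficiently small $a>0$. For $\xi\neq0$, the operator $L_{*,\xi}$ has no eigenvalues with $\Re\lambda\ge0$ and $|\Im\lambda|\le|\omega_*|/2$. For $\xi=0$, the only such eigenvalue is $\lambda=0$, and its generalized eigenspace is two-dimensional and spanned by $V_1^*:=\partial_xU_*$ and $V_2^*:=\partial_\tau U_*$.
\end{hypothesis}

When $D_*=I$ and $\eta_*=0$, the transverse wavenumber only shifts the spectra in Hypotheses~\ref{h:ff} and~\ref{h:ss} to the left. These hypotheses are then one-dimensional, and they are the one-sided versions of those in \cite{BNSZ}.

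By Lemma~\ref{l:apriori} below, $L_*$ is Fredholm with index zero. Hence there is a unique bounded linear map $\Pi$ with values in $\C^2$ that vanishes on $\Rg L_*$ and sends $V_1^*,V_2^*$ to the standard basis. We define real numbers by
\begin{equation}\label{e:coeff}
(c_*',\omega_*'):=-\Pi\big(D_*\partial_\tau^2U_*\big),\qquad (c_\mu,\omega_\mu):=-\Pi\big(\partial_\mu f_\mu(U_*)|_{\mu=0}\big).
\end{equation}
These are the solvability conditions obtained by differentiating the equation for a moving source with respect to $\eta^2$ and $\mu$. The last hypothesis describes long waves along the source.

\begin{hypothesis}\label{h:lw}
For small real $\xi$, the two eigenvalues of $L_{*,\xi}$ near zero are
\[
\lambda_j(\xi)=-\rmi s_j\xi-d_j\xi^2+\rmO(|\xi|^3),\qquad j=1,2,
\]
with real numbers $s_1\neq s_2$ and $d_1,d_2>0$.
\end{hypothesis}

We will see in \S\ref{s:det} that Euclidean symmetry forces $s_1s_2=0$ in the setting of Theorem~\ref{t:st}. We label the eigenvalues so that $s_1=0$ and put $s:=s_2\neq0$.

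\section{Uniform linear estimates}\label{s:lin}

Throughout this section, we assume Hypotheses~\ref{h:ff}--\ref{h:ss} and allow $\eta_*=0$.

\subsection{Function spaces and backgrounds}\label{s:spaces}

We use two geometries. In each, a profile $V(x,\tau)$ with transverse wavenumber $\xi$ is identified with its \emph{lift} $v$, a time-periodic function on $\R^2\times\R$:
\[
\begin{array}{llll}
\text{ring:}& \eps=1/R,\ \eta=m/R,\ x=r-R,& \xi=n\eps,\ n\in\Z,& v=\rme^{\rmi n\varphi}V(x,m\varphi-\omega_*t);\\[1ex]
\text{flat:}& \eps=0,\ \eta\ge0,\ x=z_1,& \xi\in\R,& v=\rme^{\rmi\xi z_2}V(x,\eta z_2-\omega_*t).
\end{array}
\]
With $J:=(1+\eps x)^{-1}$, the profile equation and the linearization about a function $\bar U$ read
\begin{align*}
F(U)&:=D(U_{xx}+\eps JU_x+\eta^2J^2U_{\tau\tau})+\omega U_\tau+f(U)=0,\\
L_\xi&:=D\big(\partial_x^2+\eps J\partial_x+J^2(\eta\partial_\tau+\rmi\xi)^2\big)+\omega\partial_\tau+f'(\bar U).
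\end{align*}
On lifts, $L_\xi$ acts as the uniformly parabolic operator $D\Delta-(\omega/\omega_*)\partial_t+f'(\bar U)$, with no singularity at the origin.

Fix $\alpha\in(0,1)$. For $j=0,2$, let $|V|_{j,x}$ be the supremum of the parabolic $C^{j+\alpha}$-norms of $v$ on the cylinders $B_1(z)\times\R$, taken over all $z$ with coordinate $x$. For a positive weight $\rho(x)$, let $\X^j_{\xi,\rho}$ be the space with norm
\[
\|V\|_{j,\rho}:=\sup_x\frac{|V|_{j,x}}{\rho(x)}.
\]
We omit $\xi$ when it is zero, and $\rho$ when it is identically one. A weight is \emph{outgoing} if $0\le\rho'\le a\rho$ and $\rho=\rme^{ax}$ for $x\ge0$. The main examples are $\rho_+$ and $\rme^{ax}$. The interior Schauder estimate \cite{Kr} bounds the $C^{2+\alpha}$-norm of $v$ on a cylinder by the $C^\alpha$-norm of $(\lambda-L_\xi)v$ and the supremum of $|v|$ on a larger one. For bounded $\lambda$, its constant does not depend on the geometry or on $\xi$.

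Outside the ring, the tangential wavenumber is close to $\eta_*J$. We therefore expect the radial wavenumber $K(x):=(k_*^2-\eta_*^2J^2)^{1/2}$ for $x\ge0$, and we set
\[
\kappa_0(x):=\chi(x)(K(x)-K_*).
\]

\begin{definition}\label{d:bg}
A \emph{$\delta$-background} consists of a geometry, data $(D,f,\omega)$, and a real profile $\bar U$ such that
\begin{enumerate}
\item[(a)] $\eps+|\eta^2-\eta_*^2|+|\omega-\omega_*|+|D-D_*|+\|f-f_*\|_{C^4}\le\delta$;
\item[(b)] $|\bar U(x,\tau)-U_*(x,\tau+\Psi(x))|\le\delta$ for some $\Psi$ with $\Psi(0)=0$ and $|\Psi'-\kappa_0|\le\delta$;
\item[(c)] $\|\bar U\|_2+\|\bar U_\tau\|_2\le C_0$ and $\|L_0\bar U_\tau\|_0\le\delta$.
\end{enumerate}
Here $C_0$ is a fixed constant, large enough to cover the profiles in \S\ref{s:ex}.
\end{definition}

The source $U_*$ itself is a flat $0$-background. Now take $\delta_j$-backgrounds with $\delta_j\to0$, and points with coordinates $x_j$. Move these points to the origin by a rigid motion that takes the direction of increasing $x$ to the $z_1$-direction. Along a subsequence, and up to translations, the lifts of $\bar U_j$ converge locally uniformly to
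\begin{equation}\label{e:limits}
\begin{array}{lll}
\mathrm{(I)}&0&\text{if }x_j\to-\infty,\\
\mathrm{(II)}&U_*(z_1,\eta_*z_2-\omega_*t)&\text{if }x_j\text{ is bounded},\\
\mathrm{(III)}&\uwt^*(Kz_1+qz_2-\omega_*t)&\text{if }x_j\to\infty,
\end{array}
\end{equation}
where $q\in[0,\eta_*]$ and $K^2+q^2=k_*^2$. In case (II), limits of lifts with $\xi_j\to\xi$ are lifts with wavenumber $\xi$ in the geometry of $U_*$.

\subsection{The far field}

Solutions of linear parabolic equations are always understood to grow at most exponentially in $z$.

\begin{lemma}\label{l:ff}
For each sufficiently small $a>0$, there are $C,\sigma>0$ such that solutions of the linearizations about the limits in \eqref{e:limits} have the following properties, uniformly in $q$.
\begin{enumerate}
\item[(i)] In case (I), $|v(z,0)|\le\rme^{a|z|}$ implies $|v(z,t)|\le C\rme^{a|z|-\sigma t}$ for $t\ge0$.
\item[(ii)] In case (III), $|v(z,0)|\le\rme^{az_1}$ implies $|v(z,t)|\le C\rme^{az_1-\sigma t}$ for $t\ge0$.
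\item[(iii)] In case (III), a solution $V(z_1,qz_2-\omega_*t)$ with $V$ periodic in $\tau$ and $V=\rmO(\rme^{2a|x|})$ is a constant multiple of $(\uwt^*)'$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) A contour shift in the Fourier representation of the fundamental solution $G$ gives $\int|G(z,t)|\rme^{a|z|}\,\rmd z\le C\rme^{-\sigma t}$.

(ii) Rotate the wave vector to $(k_*,0)$. The weight becomes $\rme^{ae\cdot z}$, where $e$ is a unit vector with $e_1=K/k_*\ge K_*/k_*$. After conjugating with the weight and passing to the frame of the wave train, the equation is generated by a sectorial operator with periodic coefficients. Up to imaginary shifts, its $L^2$-spectrum is the union of the spectra of $\mathcal L(\xi-\rmi ae)$ over $\xi\in\R^2$. Off this set, the resolvent has an exponentially decaying kernel and is therefore bounded on $L^\infty$. For small $\xi$,
\[
\Re\lambda_\mathrm{wt}(\xi-\rmi ae)\le-ac_\mathrm{g}e_1+C(a|\xi|+a^2),
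\]
and the remaining spectrum is bounded away from $\rmi\R$ for small $a$. The spectral bound is thus negative, uniformly in $e$, which gives (ii).

(iii) In the variables $x$ and $\theta=Kx+\tau$, the equation is $\mathcal A(\partial_x)V=0$, where $\mathcal A(\nu):=\mathcal L(-\rmi\nu e)$ and $e=(K,q)/k_*$. By Hypothesis~\ref{h:ff}(ii) and $\omega_*\neq0$, the operator $\mathcal A(\nu)$ is invertible for $\nu\in\rmi\R\setminus\{0\}$. For $\nu=\rmi y$, the symbol of its differential part on $\rme^{\rmi j\theta}$ has modulus at least $c(|(k_*j,0)+ye|^2+|j|)$. Hence $\mathcal A(\nu)^{-1}$ is bounded for large $|\Im\nu|$ and small $|\Re\nu|$. For small $a$, its only singularity in $|\Re\nu|\le3a$ is therefore at $\nu=0$. This is a simple pole, because the critical eigenvalue is $-c_\mathrm{g}e_1\nu+\rmO(\nu^2)$.

The function $g:=\mathcal A(\partial_x)(\chi V)$ is smooth and has compact support in $x$. Let $\hat g$ be its two-sided Laplace transform. Then $\chi V$ and $(\chi-1)V$ are the inverse transforms of $\mathcal A^{-1}\hat g$ along $\Re\nu=3a$ and $\Re\nu=-3a$, respectively. Their difference $V$ is the residue at $\nu=0$, which is a multiple of $(\uwt^*)'$.
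\end{proof}

From now on, we fix $a$ so small that Lemma~\ref{l:ff} and Hypothesis~\ref{h:ss} apply.

\subsection{The core}

The linear evolution about any background grows at a uniformly bounded exponential rate in the weighted supremum norms. We can therefore fix $\Lambda$ so that $\lambda-L_\xi:\X^2_{\xi,\rho}\to\X^0_{\xi,\rho}$ is invertible for $\Re\lambda\ge\Lambda$ and all outgoing weights.

\begin{lemma}\label{l:apriori}
There are $\delta,C,X>0$ such that, for every $\delta$-background, every outgoing weight, every $\xi$, and every $\lambda$ with $0\le\Re\lambda\le\Lambda$ and $|\Im\lambda|\le|\omega_*|$,
\begin{equation}\label{e:apriori}
\|V\|_{2,\rho}\le C\Big(\|(\lambda-L_\xi)V\|_{0,\rho}+\sup_{|x|\le X}|V|\Big),\qquad V\in\X^2_{\xi,\rho}.
\end{equation}
Moreover, $\lambda-L_\xi$ is Fredholm with index zero.
\end{lemma}

\begin{proof}
Otherwise, there are sequences with $\delta_j\to0$, $X_j\to\infty$, and $\|V_j\|_{2,\rho_j}=1$ along which the right-hand side tends to zero. By the Schauder estimate, there are points at which $|V_j|\ge c\rho_j(x_j)$, and necessarily $|x_j|\to\infty$. Centered at these points, a subsequence of $v_j/\rho_j(x_j)$ converges to a nonzero time-periodic function $v$. Then $\rme^{\lambda t}v$ solves the linearization in case (I) or (III), where $\lambda=\lim\lambda_j$. For all $t\le0$, this solution is bounded by $C\rme^{a|z|}$ or $C\rme^{az_1}$, respectively. Applying Lemma~\ref{l:ff} from an initial time that tends to $-\infty$ gives $v=0$, a contradiction.

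The last term in \eqref{e:apriori} is compact, so $\lambda-L_\xi$ is semi-Fredholm on the whole rectangle. Its index is constant there and vanishes at $\lambda=\Lambda$. Note that this proof does not use Hypothesis~\ref{h:ss}.
\end{proof}

Truncations of $V_1^*,V_2^*$ converge to these functions in $\X^0_{\rho_+}$. We can therefore choose smooth real functions $h=(h_1,h_2)$, with compact support in $x$, that $\Pi$ maps to the standard basis. We also choose a map $\ell$ into $\C^2$, given by integration against compactly supported real functions of $(x,\tau)$, that sends $V_1^*,V_2^*$ to the standard basis. Consider the bordered system
\begin{equation}\label{e:border}
(\lambda-L_\xi)V-b\cdot h=g,\qquad\ell(V)=d
\end{equation}
for the unknown $(V,b)\in\X^2_{\xi,\rho}\times\C^2$.

\begin{lemma}\label{l:border}
For small $\delta$, $|\xi|$, and $|\lambda|$, and for every outgoing weight, \eqref{e:border} has a unique solution, and
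\[
\|V\|_{2,\rho}+|b|\le C(\|g\|_{0,\rho}+|d|).
\]
Suppose that $\delta_j,\xi_j\to0$ and $d_j\to d$, and that $g_j$ is bounded in norm and converges locally uniformly to $g$. Then $(V_j,b_j)$ converges locally to the solution of the corresponding system for $L_*$.
\end{lemma}

\begin{proof}
Let $\lambda=0$. The homogeneous system for $L_*$ has only the trivial solution: applying $\Pi$ gives $b=0$, and then $\ell(V)=0$ gives $V=0$. If the estimate failed, there would be a sequence with $\delta_j,\xi_j\to0$ and $\|V_j\|_{2,\rho_j}+|b_j|=1$ whose data tend to zero. Every local limit solves the homogeneous system for $L_*$. Thus $b_j\to0$ and $V_j\to0$ locally uniformly, which contradicts \eqref{e:apriori}. The system has index zero, so it is uniquely solvable. A Neumann series extends this to small $\lambda$. The convergence statement follows from local compactness and uniqueness of the limit.
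\end{proof}

The same Neumann series allows us to add to $L_\xi$ any operator from $\X^2_{\xi,\rho}$ to $\X^0_{\xi,\rho}$ of small norm. The convergence statement persists if these operators converge locally as well. We record two consequences.
\begin{itemize}
\item For $\lambda=0$ and $d=0$, write $b=b[g]$. For $L_*$, we have $b[g]=-\Pi g$.
\item For $g=0$, write $b=M(\lambda)d$. The $2\times2$ matrix $M(\lambda)$ is analytic in $\lambda$. The small eigenvalues of $L_\xi$ are the zeros of $\det M$, and their algebraic multiplicities are the orders of these zeros \cite{SZ}. For $L_*$, applying $\Pi$ to \eqref{e:border} gives
\begin{equation}\label{e:Mstar}
M_*(\lambda)=\lambda I+\rmO(\lambda^2).
\end{equation}
\end{itemize}

\subsection{The phase}

Lemma~\ref{l:border} allows solutions to grow like $\rme^{ax}$. We now show that only their phase can grow. Let $P:=\bar U_\tau$, and decompose a profile with $\xi=0$ as
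\begin{equation}\label{e:dec}
V=w+\psi(x)P,\qquad\psi(x):=\chi(x)\frac{\langle V(x,\cdot),P(x,\cdot)\rangle}{\langle P(x,\cdot),P(x,\cdot)\rangle}.
\end{equation}
We define
\begin{equation}\label{e:Lt}
\tilde LV:=L_0V-\psi L_0P=L_0w+\mathcal K\psi',\qquad
\mathcal K\kappa:=D(\kappa'P+2\kappa P_x+\eps J\kappa P).
\end{equation}
By Definition~\ref{d:bg}(c), $\tilde L-L_0$ has norm $\rmO(\delta)$. Let $N_V(x):=|w|_{2,x}+\|\psi'\|_{C^{1+\alpha}([x-1,x+1])}$.

\begin{lemma}\label{l:phase}
There are $\delta,C,X>0$ such that the following holds for every $\delta$-background and every positive weight with $|\rho'|\le a\rho$. If $|V|_{2,x}=\rmO(\rme^{ax})$ for $x\ge-2$, then
\[
\sup_{x\ge0}\frac{N_V(x)}{\rho(x)}\le C\Big(\sup_{x\ge-2}\frac{|\tilde LV|_{0,x}}{\rho(x)}+\sup_{|x|\le X}\frac{|V|}{\rho(0)}\Big).
\]
\end{lemma}

\begin{proof}
Replacing $\rho$ by $\rho+t\rme^{ax}$ and letting $t\downarrow0$ at the end, we may assume that the left-hand side is finite. Suppose that it equals one along a sequence with $\delta_j\to0$ and $X_j\to\infty$ for which the right-hand side tends to zero. Choose $x_j$ with $N_{V_j}(x_j)\ge\rho_j(x_j)/2$. The Schauder estimate rules out bounded subsequences, so $x_j\to\infty$. Put
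\[
\tilde V_j:=\frac{V_j-\psi_j(x_j)P_j}{\rho_j(x_j)}.
\]
Subtracting a constant multiple of $P_j$ changes neither $N$ nor $\tilde L$ near $x_j$. Thus $\tilde V_j$ is bounded in the local $C^{2+\alpha}$-norms by $C(1+|x-x_j|)\rme^{a|x-x_j|}$. Furthermore,
\[
L_0\tilde V_j=\frac{\tilde LV_j+(\psi_j-\psi_j(x_j))L_0P_j}{\rho_j(x_j)}\longrightarrow0
\]
in $C^\alpha$ on bounded neighborhoods of $x_j$. By Lemma~\ref{l:ff}(iii), every limit of $\tilde V_j$ is a multiple of $(\uwt^*)'$. This multiple is zero, because $\tilde V_j(x_j,\cdot)$ is orthogonal to $P_j(x_j,\cdot)$. The Schauder estimate now gives $N_{V_j}(x_j)/\rho_j(x_j)\to0$, a contradiction.
\end{proof}

\section{Constructing the spiral waves}\label{s:ex}

In this section, we prove Theorem~\ref{t:ex}. We fix $m$ and $(D,f)$. The unknowns are a remainder $w$, a wavenumber correction $\kappa$, and
\[
p:=(\eta^2-\eta_*^2,\ \omega-\omega_*),
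\]
which also determines $R=m/\eta$. We regard $w$ and $\kappa$ as functions of $(r,\tau)$ and $r$, so that their norms do not depend on $p$. We seek $U=\bar U+w$, where
\[
W(x,\tau):=\chi(3+4\eps x)\,U_*\Big(x,\tau+\int_0^x\kappa_0\Big),\qquad
\bar U(x,\tau):=W\Big(x,\tau+\int_0^x\kappa\Big).
\]
The cut-off makes $W$ vanish for $r\le R/4$.

\subsection{The residual}

The map $F$ is affine in $(\eta^2,\omega)$ for fixed $\eps$, so that
\[
F(W)=F_0+p_1J^2DW_{\tau\tau}+p_2W_\tau,
\]
where $F_0$ is $F(W)$ with $(\eta,\omega)$ replaced by $(\eta_*,\omega_*)$. We claim that $F_0$ and its first derivatives are $\rmO(\delta)$. Replacing $(D,f)$ by $(D_*,f_*)$ costs $\rmO(\delta)$, and the cut-off contributes exponentially small terms. What remains is $D_*$ applied to
\begin{equation}\label{e:res}
2\kappa_0\partial_{x\tau}U_*+\big(\kappa_0^2+\eta_*^2(J^2-1)\big)\partial_\tau^2U_*+\kappa_0'\partial_\tau U_*+\eps J(\partial_xU_*+\kappa_0\partial_\tau U_*).
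\end{equation}
We have $|\kappa_0|\le C\eps|x|$ and $|\kappa_0'|+|\kappa_0''|\le C\eps$, so the last two terms are $\rmO(\eps)$. For $x\le1$, the first two terms are $\rmO(\eps)$ because $U_*$ decays exponentially. For $x\ge1$, the choice of $K$ gives
\[
2\kappa_0K_*+\kappa_0^2+\eta_*^2(J^2-1)=0.
\]
The first two terms in \eqref{e:res} therefore add up to $2\kappa_0\partial_\tau(\partial_xU_*-K_*\partial_\tau U_*)$. This is $\rmO(\eps)$, since the bracket decays exponentially. The derivatives are estimated in the same way, and the claim follows.

With $P=\bar U_\tau$ and $\mathcal K$ as in \eqref{e:Lt}, the chain rule gives
\[
F(\bar U)=F(W)\Big(x,\tau+\int_0^x\kappa\Big)+\mathcal K\kappa-\kappa^2DP_\tau.
\]
Let $\mathcal B_\varrho$ be the set on which $\|w\|_2+\|\kappa\|_{C^{1+\alpha}}+|p|\le\varrho$. For small $\varrho$, we have on this set
\begin{equation}\label{e:split}
F(\bar U+w)=L_0w+\mathcal K\kappa+p\cdot H+\mathcal N,\qquad H:=(J^2DP_\tau,\,P),\qquad\|\mathcal N\|_0\le C(\delta+\varrho^2),
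\end{equation}
where $L_0$ is the linearization about $\bar U$. Since $L_0P=\partial_\tau F(\bar U)$, each such $\bar U$ is a $C(\delta+\varrho)$-background.

\subsection{The fixed point}\label{s:fix}

Given $(w,\kappa,p)\in\mathcal B_\varrho$, we solve the linear problem
\begin{equation}\label{e:linstep}
\tilde LV+p^+\cdot H+\mathcal N=0,\qquad\ell(V)=0
\end{equation}
for $(V,p^+)\in\X^2_{\rho_+}\times\R^2$. By Lemma~\ref{l:border}, applied to $\tilde L$, this amounts to solving $b[\mathcal N+p^+\cdot H]=0$. As $\delta,\varrho\to0$, the matrix with columns $b[H_1]$ and $b[H_2]$ converges to
\[
-\big(\Pi(D_*\partial_\tau^2U_*),\ \Pi V_2^*\big)=\begin{pmatrix}c_*'&0\\\omega_*'&-1\end{pmatrix},
\]
which is invertible. Hence \eqref{e:linstep} has a unique solution, and $\|V\|_{2,\rho_+}+|p^+|\le C\|\mathcal N\|_0$.

Decompose $V=w^++\psi P$ as in \eqref{e:dec}, and set $\kappa^+:=\psi'$. Lemma~\ref{l:phase} with $\rho=1$ controls $(w^+,\kappa^+)$ for $x\ge0$. For $x\le0$, we have $\psi=0$ and $\rho_+=1$. Altogether,
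\[
\|w^+\|_2+\|\kappa^+\|_{C^{1+\alpha}}+|p^+|\le C(\delta+\varrho^2).
\]
For $\varrho=2C\delta$ and small $\delta$, the map $(w,\kappa,p)\mapsto(w^+,\kappa^+,p^+)$ thus sends $\mathcal B_\varrho$ into itself.

Give $\mathcal B_\varrho$ the topology of locally uniform convergence of the lift of $w$ in the parabolic $C^2$-norm and of $\kappa$ in $C^1$. It is then a compact convex subset of a Fr\'echet space. The map is continuous: along a convergent sequence, the coefficients and data of \eqref{e:linstep} converge locally, and every local limit of the solutions is the unique solution of the limiting problem. The Schauder--Tychonoff theorem provides a fixed point. By \eqref{e:Lt}, \eqref{e:split}, and \eqref{e:linstep}, it satisfies $F(\bar U+w)=0$.

The solution $U=\bar U+w$ is smooth and obeys the first estimate in Theorem~\ref{t:ex}. It is itself a $C\delta$-background. From now on, $L_\xi$ denotes the linearization about $U$, so that $L_0U_\tau=0$ and $\tilde L=L_0$.

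\subsection{Far-field asymptotics}\label{s:asy}

Differentiating $F(U)=0$ with respect to $x$ gives
\begin{equation}\label{e:Ux}
L_0U_x=D\big(2\eps\eta^2J^3U_{\tau\tau}+\eps^2J^2U_x\big).
\end{equation}
The right-hand side is $\rmO(\eps J)$ for $x\ge-3$, and $\eps J=1/r$. Lemma~\ref{l:phase} with $V=U_x$ and $\rho=\rme^{-ax}+\eps J$ yields
\[
U_x=\tilde K(x)U_\tau+\tilde w,\qquad|\tilde w|_{2,x}+|\tilde K'(x)|\le C\rho(x),\qquad x\ge0.
\]
Differentiating once more, we find $U_{xx}=\tilde K^2U_{\tau\tau}+\rmO(\rho)$, and hence
\[
(\tilde K^2+\eta^2J^2)DU_{\tau\tau}+\omega U_\tau+f(U)=\rmO(\rho).
\]
For small $\delta$ and for $x$ beyond a fixed constant, $\tilde K(x)$ is close to $K(x)$, and $U(x,\cdot)$ is close in $C^2(\T)$ to a translate of $\uwt^*$. The condition $\langle U(x,\cdot-\Theta)-\uwt^*,(\uwt^*)'\rangle=0$ then defines a smooth phase $\Theta$. Differentiating this condition gives $\Theta'=\tilde K+\rmO(\rho)$. Since \eqref{e:wtmap} is a local diffeomorphism,
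\[
\|U(x,\cdot-\Theta)-\uwt\|_{C^2}+|\tilde K^2+\eta^2J^2-k^2|\le C\rho.
\]
As $\eta J=m/r$, this proves \eqref{e:arch}. On the remaining bounded range of $x$, the estimate is trivial. This completes the proof of Theorem~\ref{t:ex}.\qed

\section{Spectral stability}\label{s:st}

We now prove Theorem~\ref{t:st}. The asymptotic wave train is stable by the remark after \eqref{e:wtmap}, so it remains to study $\Phi$. Terms $\rmo(1)$ tend to zero as $\delta\to0$, and $\rmO(\eps^\infty)$ denotes terms bounded by $C_j\eps^j$ for every $j$.

\subsection{Reduction to small eigenvalues}

\begin{lemma}\label{l:qc}
For small $\delta$, the essential spectral radius of $\Phi$ on $Y_a$ is less than one.
\end{lemma}

\begin{proof}
We use the equivalent norm $\|v\|=\sup|v|/\rho_+$ and put $T=2\pi/|\omega|$. We claim that there are $l\in\mathbb N$ and $X$ such that, for small $\delta$, solutions of the linearized equation satisfy
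\[
|v(z,lT)|\le\tfrac12\rho_+(x)\|v(\cdot,0)\|\qquad\text{for }|x|\ge X.
\]
Suppose that this fails for a given $l$ along a sequence with $\delta_j\to0$, $|x_j|\to\infty$, and $\|v_j(\cdot,0)\|=1$. A subsequence of the recentered functions $v_j/\rho_+(x_j)$ converges for $t>0$ to a solution in case (I) or (III). At $t=1$, the limit is bounded by $C\rme^{a|z|}$ or $C\rme^{az_1}$, with $C$ independent of $l$. Lemma~\ref{l:ff} gives a contradiction if $l$ is large.

The claim shows that $\Phi^l$ is the sum of an operator of norm at most $\frac12$ and of $\Phi^l$ followed by a compactly supported cut-off. The latter is compact by parabolic smoothing.
\end{proof}

The spectrum of $\Phi$ on and outside the unit circle thus consists of finitely many eigenvalues. Let $\mathcal E$ be the sum of their generalized eigenspaces, which has finite dimension. In the frame that rotates with the spiral, the linearized equation is autonomous. Its flow and the rotation by $2\pi/m$ commute with each other and with $\Phi$, so both act on $\mathcal E$.

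On an eigenspace of the rotation with eigenvalue $\rme^{2\pi\rmi n/m}$, functions have the form $\rme^{\rmi n\varphi}V(r-R,m\varphi)$. There the generator of the flow is $L_{n\eps}+\rmi n\omega/m$, and $\Phi$ acts as $\rme^{TL_{n\eps}}$. Replacing $n$ by $n+m$ shifts the eigenvalues of $L_{n\eps}$ by $-\rmi\omega$. Hence $\mathcal E$ is the direct sum of the generalized eigenspaces of the operators $L_{n\eps}$, $n\in\Z$, on $\X^2_{n\eps,\rho_+}$ that belong to eigenvalues with
\begin{equation}\label{e:strip}
\Re\lambda\ge0,\qquad-|\omega|/2<\Im\lambda\le|\omega|/2.
\end{equation}
The functions $u_t$ and $u_{z_1}\pm\rmi u_{z_2}$ show that
\begin{equation}\label{e:sym}
\lambda=0\text{ is an eigenvalue of }L_{n\eps}\text{ for }n=0,\pm1.
\end{equation}
For part (ii), we must show that these three eigenvalues are simple and that there are no others in \eqref{e:strip}.

\begin{lemma}\label{l:loc}
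Along any sequence of $\delta_j$-backgrounds with $\delta_j\to0$, eigenvalues $\lambda_j$ of $L_{\xi_j}$ that lie in \eqref{e:strip} satisfy $(\lambda_j,\xi_j)\to(0,0)$.
\end{lemma}

\begin{proof}
Normalize the eigenfunctions by $\|V_j\|_{2,\rho_+}=1$. We have $\Re\lambda_j\le\Lambda$, so \eqref{e:apriori} gives $\sup_{|x|\le X}|V_j|\ge1/C$. Up to a factor of modulus one, the tangential derivative of the lift is $J(\eta\partial_\tau+\rmi\xi_j)V_j$, and its time derivative is $-\omega_*\partial_\tau V_j$. Both are bounded for $|x|\le X$, so $\xi_j$ is bounded. Every limit point $(\lambda,\xi)$ therefore gives an eigenvalue $\lambda$ of $L_{*,\xi}$. Hypothesis~\ref{h:ss} implies that $(\lambda,\xi)=(0,0)$.
\end{proof}

\subsection{The reduced determinant}\label{s:det}

Let $E_n(\lambda)$ be the determinant of the matrix $M(\lambda)$ that belongs to $L_{n\eps}$. It is defined for small $|\lambda|$ and $|n\eps|$. We wish to treat $n$ as a complex variable, which the origin of the plane prevents. We therefore put $\vartheta:=\chi(3+4\eps x)J$ and introduce
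\[
L(\nu):=L_0+2\nu\vartheta\eta JD\partial_\tau+\nu^2\vartheta^2D:\ \X^2_\rho\to\X^0_\rho.
\]
For $\nu=\rmi\xi$, this operator has the same coefficients as $L_\xi$ in $r\ge R/2$. Let $M(\lambda,\nu)$ be the matrix of the bordered system for $\lambda-L(\nu)$, and let $E:=\det M$. By Lemma~\ref{l:border} and the remarks after it, $E$ is analytic and bounded on a fixed polydisk and real for real arguments. As $\delta\to0$, it converges uniformly on a smaller polydisk to the determinant $E_*$ of the line source. The zeros of $E_*(\cdot,\rmi\xi)$ are the small eigenvalues of $L_{*,\xi}$.

\begin{lemma}\label{l:compare}
We have $E_n(\lambda)=E(\lambda,\rmi n\eps)+\rmO(\rme^{-aR/4})$, uniformly for small $|\lambda|$ and $|n\eps|$.
\end{lemma}

\begin{proof}
Let $(V,b)$ solve the bordered system for $L(\rmi n\eps)$ with $g=0$ and $|d|=1$. Using the outgoing weight $\rme^{ax}$, we see that $|V|_{2,x}\le C\rme^{ax}$. The function $\chi(2+4\eps x)V$ is supported in $r\ge R/2$. Together with the same $b$ and $d$, it solves \eqref{e:border} for $L_{n\eps}$ with a commutator $g$ on the right-hand side. This commutator is supported in $x\le-R/4$, so $\|g\|_{0,\rho_+}\le C\rme^{-aR/4}$. Lemma~\ref{l:border} with the weight $\rho_+$ gives the claim.
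\end{proof}

By \eqref{e:Mstar}, $E_*(\lambda,0)=\lambda^2+\rmO(\lambda^3)$. The Weierstrass preparation theorem gives, on a fixed polydisk,
\begin{equation}\label{e:weier}
E(\lambda,\nu)=e(\lambda,\nu)\big(\lambda^2+\fp(\nu)\lambda+\fq(\nu)\big),
\end{equation}
where $e$ is bounded away from zero. The factors are real for real arguments. They are given by Cauchy integrals, so they converge uniformly to the factors $e_*,\fp_*,\fq_*$ of $E_*$, and $e_*(0,0)=1$. The next lemma contains everything we need to know about the effect of curvature.

\begin{lemma}\label{l:key}
We have
\[
\fq(0)=0,\qquad\fp(0)=(\beta+\rmo(1))\eps,\qquad\fq(\nu)=\nu(\nu^2+\eps^2)g(\nu)+\rmO(\eps^\infty).
\]
Here $g$ is analytic, is real for real $\nu$, and converges uniformly on a fixed disk to an analytic function $g_*$ with $\fq_*(\nu)=\nu^3g_*(\nu)$.
\end{lemma}

\begin{proof}
Since $L_0U_\tau=0$, we have $M(0,0)\ell(U_\tau)=0$, and hence $\fq(0)=0$. Next, let $V:=\chi(3+4\eps x)U_x$ and $g_0:=-L_0V$. By \eqref{e:Ux}, $g_0/\eps$ is bounded in $\X^0_{\rho_+}$ and converges locally to $-2\eta_*^2D_*\partial_\tau^2U_*$. The pair $(V,0)$ solves \eqref{e:border} with $\lambda=0$ and data $(g_0,\ell(U_x))$. Linearity, Lemma~\ref{l:border}, and \eqref{e:coeff} give
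\[
M(0,0)\ell(U_x)=-b[g_0]=2\eta_*^2\eps\big((c_*',\omega_*')+\rmo(1)\big).
\]
The vectors $\ell(U_x)$ and $\ell(U_\tau)$ converge to the standard basis. Thus $M(0,0)=\rmO(\eps)$, and its trace is $(\beta+\rmo(1))\eps$. Since $\partial_\lambda M(0,0)\to I$ by \eqref{e:Mstar}, we obtain
\[
e(0,0)\fp(0)=\partial_\lambda E(0,0)=(\beta+\rmo(1))\eps.
\]

By \eqref{e:sym} and Lemma~\ref{l:compare}, $\fq(\pm\rmi\eps)=\rmO(\rme^{-aR/4})$. The quadratic polynomial that interpolates $\fq$ at $0$ and $\pm\rmi\eps$ is therefore $\rmO(\eps^\infty)$. The remainder of this interpolation is $\nu(\nu^2+\eps^2)g(\nu)$, with
\[
g(\nu)=\frac1{2\pi\rmi}\oint\frac{\fq(\zeta)\,\rmd\zeta}{\zeta(\zeta^2+\eps^2)(\zeta-\nu)},
\]
where the integral is over a fixed circle. This formula gives the remaining assertions.
\end{proof}

For $n=0$, we have $L(0)=L_0$, and the zeros of \eqref{e:weier} are $0$ and $-\fp(0)=-(\beta+\rmo(1))\eps$. This proves Theorem~\ref{t:st}(i).

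Now assume Hypothesis~\ref{h:lw}. Lemma~\ref{l:key} shows that $\lambda_1(\xi)\lambda_2(\xi)=\fq_*(\rmi\xi)=\rmO(\xi^3)$, so that $s_1s_2=0$, as announced in \S\ref{s:hyp}. With $s_1=0$ and $s_2=s$, we find
\begin{equation}\label{e:pstar}
\fp_*(\rmi\xi)=\rmi s\xi+(d_1+d_2)\xi^2+\rmO(\xi^3),\qquad g_*(0)=-sd_1.
\end{equation}

\subsection{Locating the roots}

Let $\beta>0$ and $\xi=n\eps$. By Lemma~\ref{l:loc}, it suffices to consider $(\lambda,\xi)$ in an arbitrarily small neighborhood of zero. From now on, $\rmo(1)$ refers to the limit $(\delta,\xi)\to0$. Lemmas~\ref{l:compare} and~\ref{l:key} give
\begin{equation}\label{e:quad}
\frac{E_n(\lambda)}{e(\lambda,\rmi\xi)}=\lambda^2+\fp\lambda+\tilde\fq+\rmO(\eps^\infty),\qquad
\fp=\fp(\rmi\xi),\quad\tilde\fq=\rmi\xi(\xi^2-\eps^2)G,\quad G=-g(\rmi\xi).
\end{equation}
The Taylor coefficients of $\fp$ and $g$ are real and converge as $\delta\to0$. Thus \eqref{e:pstar} implies
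\begin{equation}\label{e:parts}
\begin{aligned}
\Re\fp&=(\beta+\rmo(1))\eps+(d_1+d_2+\rmo(1))\xi^2,&\qquad\Im\fp&=(s+\rmo(1))\xi,\\
\Re G&=sd_1+\rmo(1),&\Im G&=\rmO(\xi).
\end{aligned}
\end{equation}

\paragraph{The case $\mathbf{|n|\le1}$:} Here $\tilde\fq=0$, and the quadratic in \eqref{e:quad} has the roots $0$ and $-\fp$, with $\Re\fp\ge\beta\eps/2$. By Rouch\'e's theorem, $E_n$ has one simple zero within distance $\eps^3$ of each root and no other small zeros. The first of these zeros is exactly $0$ by \eqref{e:sym}. The second has negative real part.

\paragraph{The case $\mathbf{|n|\ge2}$:} Now $\frac34\xi^2\le\xi^2-\eps^2\le\xi^2$. Moreover, $|\fp|$ is comparable to $|\xi|$, and $\tilde\fq=\rmO(|\xi|^3)$. The roots of the quadratic are therefore
\[
\lambda^\mathrm{s}=-\frac{\tilde\fq}{\fp}+\rmO(|\xi|^3),\qquad\lambda^\mathrm{f}=-\fp-\lambda^\mathrm{s}.
\]
From \eqref{e:parts},
\[
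\Re(\tilde\fq\,\bar\fp)=\xi(\xi^2-\eps^2)(\Re G\Im\fp-\Im G\Re\fp)=(d_1s^2+\rmo(1))\,\xi^2(\xi^2-\eps^2).
\]
Consequently,
\[
\Re\lambda^\mathrm{s}=-(d_1s^2+\rmo(1))\frac{\xi^2(\xi^2-\eps^2)}{|\fp|^2}\le-c\xi^2
\]
for some $c>0$. Since $|\fp|^2\ge(s^2+\rmo(1))\xi^2$, we also have $-\Re\lambda^\mathrm{s}\le(d_1+\rmo(1))\xi^2$, and hence
\[
\Re\lambda^\mathrm{f}\le-(\beta+\rmo(1))\eps-(d_2+\rmo(1))\xi^2.
\]
Both real parts are at most $-c\eps^2$. By \eqref{e:quad}, every small zero of $E_n$ lies within $\rmO(\eps^\infty)$ of one of these roots, so it has negative real part.

\medskip
We conclude that $\mathcal E$ is spanned by the three symmetry modes. For fixed $n$, we have $\fp=\eps(\beta+\rmi sn+\rmo(1))$ and $\tilde\fq=\rmi\eps^3n(n^2-1)(sd_1+\rmo(1))$, which gives \eqref{e:exp}. This completes the proof of Theorem~\ref{t:st}.\qed

\section{Sources in one space dimension}\label{s:1d}

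\subsection{Proof of Theorem~\ref{t:1d}}

\paragraph{Existence of the line source.} We apply the construction of \S\ref{s:ex} in the flat geometry, with $\eps=0$, $\eta_*=0$, $f=f_\mu$, and $\delta=C|\mu|$. In this case, $\kappa_0=0$, $W=U_*$, and $F_0=f_\mu(U_*)-f_0(U_*)$. Put $\eta_0^2:=-\mu c_\mu/c_*'>0$, and restrict $\mathcal B_\varrho$ by requiring
\[
\eta_0^2/4\le p_1=\eta^2\le4\eta_0^2.
\]
The norms for these values of $\eta$ are uniformly equivalent, since the lifts differ by a bounded rescaling of $z_2$. We define $\mathcal B_\varrho$ with the norm for $\eta_0$.

The only new point is that the restriction on $p_1$ is preserved. As $\mu\to0$, the function $\mathcal N/\mu$ is bounded and converges locally to $\partial_\mu f_\mu(U_*)|_{\mu=0}$, uniformly on $\mathcal B_\varrho$. The first component of $b[\mathcal N+p^+\cdot H]=0$ therefore reads
\[
c_\mu\mu+c_*'p_1^+=\rmo(\mu).
\]
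Hence $p_1^+=\eta_0^2(1+\rmo(1))$, and \S\ref{s:fix} yields a solution $U$ with $\eta^2=\eta_0^2(1+\rmo(1))$.

The argument of \S\ref{s:asy}, now with $\rho=\rme^{-ax}$, shows that $U$ converges exponentially to a wave train as $x\to\infty$. Next, apply \eqref{e:apriori} to the kernel elements $U_x$ and $U_\tau$ with the weights $\max(\rme^{ax},t)$, and let $t\downarrow0$. This gives $U_x,U_\tau=\rmO(\rme^{ax})$, so $U$ converges exponentially to an equilibrium near $0$ as $x\to-\infty$. After translations in $u$ and $\tau$, Hypothesis~\ref{h:so} holds, and Hypothesis~\ref{h:ff} holds by openness.

\paragraph{Spectrum of the line source.} By Lemma~\ref{l:loc}, only small $(\lambda,\xi)$ can occur in \eqref{e:strip}. Since $D=I$,
\[
L_\xi=L_0+\zeta\partial_\tau-\xi^2,\qquad\zeta=2\rmi\eta\xi.
\]
The operator $\partial_\tau:\X^2_{\rho_+}\to\X^0_{\rho_+}$ is bounded uniformly in $\eta$. The matrix $M(\lambda,\zeta)$ of the bordered system for $\lambda-L_0-\zeta\partial_\tau$ is therefore analytic on a fixed polydisk, and it converges to $M_*(\lambda,\zeta)$ as $\mu\to0$. We have $M(0,0)=0$, because $U_x$ and $U_\tau$ lie in the kernel of $L_0$.

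The identity $L_*(x\partial_\tau U_*)=2\partial_{x\tau}U_*$ gives $\Pi\partial_\tau V_1^*=0$. Together with \eqref{e:coeff}, this yields
\[
M_*(\lambda,\zeta)=\lambda I+\zeta\begin{pmatrix}0&c_*'\\0&\omega_*'\end{pmatrix}+\rmO(|\lambda|^2+|\zeta|^2).
\]
Thus $\zeta^{-2}\det M(\zeta y,\zeta)$ is analytic in $(y,\zeta)$, and at $\zeta=0$ it converges to $y(y+\omega_*')$. Since $\omega_*'\neq0$, it has two simple roots $y_{1,2}(\zeta)$. They are analytic and bounded on a fixed disk, and real for real $\zeta$. They account for both small zeros of $\det M(\cdot,\zeta)$. The small eigenvalues of $L_\xi$ are therefore
\[
\lambda_j(\xi)=-\xi^2+2\rmi\eta\xi\,y_j(2\rmi\eta\xi),\qquad\Re\lambda_j(\xi)=-(1+\rmO(\eta^2))\xi^2.
\]
This verifies Hypotheses~\ref{h:ss} and~\ref{h:lw}, with $s_j=-2\eta y_j(0)$ and $d_j=1+\rmO(\eta^2)$. Decreasing $a$ shrinks the space and keeps $U_x$ and $U_\tau$ in it, so the hypotheses hold for all smaller $a$ as well.

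Finally, the coefficients $(c',\omega')$ of the new source are determined by $b[U_{\tau\tau}+c'U_x+\omega'U_\tau]=0$. By Lemma~\ref{l:border}, they converge to $(c_*',\omega_*')$. Theorems~\ref{t:ex} and~\ref{t:st} now apply to the new source.\qed

\subsection{Proof of Corollary~\ref{c:gl}}

We verify the assumptions of Theorem~\ref{t:1d} for \eqref{e:cgl} at $\mu=\gamma^2-1$.

\paragraph{The source and its coefficients.} Let $S(x):=(1+\rme^{-2x})^{-1}$, so that $S'=2S(1-S)$. Substitution shows that
\[
U(x,\tau)=\sqrt{\varsigma S(\varsigma x)}\,\rme^{\rmi(\gamma x+\tau)}
\]
solves $U_{xx}+cU_x+\omega U_\tau+f_\mu(U)=0$ when
\[
c=4(1-\varsigma),\qquad\omega=-\gamma(4-2\varsigma),\qquad\mu=\gamma^2-4\varsigma+3\varsigma^2.
\]
For $\varsigma=1$, we obtain a standing front $U_*$ with $k_*=\gamma$, $\omega_*=-2\gamma$, and $\mu=\gamma^2-1$. Differentiating with respect to $\varsigma$ gives $U_*-2V_1^*+\gamma V_2^*\in\Rg L_*$. Since $\partial_\mu f_\mu(U_*)=U_*=-\partial_\tau^2U_*$, it follows, once Hypothesis~\ref{h:ss} is known, that
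\[
c_\mu=-2,\qquad c_*'=2,\qquad\omega_*'=-\gamma.
\]

\paragraph{The far field.} Write perturbations as $U_*(v+\rmi w)$. The linearization becomes autonomous, with eigenvalue problem
\begin{equation}\label{e:evp}
\begin{aligned}
\lambda v&=v''+2(1-S)v'-2\gamma w'+(8S-12S^2)v,\\
\lambda w&=w''+2(1-S)w'+2\gamma v'+4\gamma Sv.
\end{aligned}
\end{equation}
The eigenvalues of $L_*$ are those of \eqref{e:evp} shifted by $\rmi\omega_*\Z$, and admissible eigenfunctions satisfy $\sqrt S\,(v,w)=\rmO(\rho_+)$. For $\lambda=0$, we have the solutions $(0,1)$ and $(1-S,0)$, which correspond to $V_2^*$ and $V_1^*-\gamma V_2^*$.

The rest state is stable because $\mu<0$. At $S=1$, solutions proportional to $\rme^{\nu x}$ require $\lambda=\Lambda_\pm(\nu)$, where
\[
\Lambda_\pm(\nu):=\nu^2-2\pm2\sqrt{1-\gamma^2\nu(\nu+2)}.
\]
For $\Re\zeta>0$, we have $(\Re\sqrt\zeta)^2\le\Re\zeta+(\Im\zeta)^2/(4\Re\zeta)$. This gives
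\[
\Re\Lambda_\pm(\rmi\xi)\le-(1-\gamma^2-\gamma^4)\xi^2.
\]
Furthermore, $\Lambda_-(0)=-4$ and $\Lambda_+'(0)=-2\gamma^2$. Hence Hypothesis~\ref{h:ff} holds with $c_\mathrm{g}=2\gamma^2$.

\paragraph{Eigenvalues away from zero.} For $\gamma=0$, the system \eqref{e:evp} decouples into two self-adjoint Schr\"odinger problems for $\sqrt S\,v$ and $\sqrt S\,w$. At $\lambda=0$, they have the positive solutions $\sqrt S(1-S)$ and $\sqrt S$, so both operators are nonpositive. For each $r_0>0$, their resolvents are bounded from $L^2$ to $H^2$ uniformly on $\{\Re\lambda\ge0,\ |\lambda|\ge r_0\}$. The $\gamma$-terms and conjugation by a small exponential weight are small perturbations from $H^2$ to $L^2$. There are therefore no eigenvalues in this set when $\gamma$ and $a$ are small.

\paragraph{Eigenvalues near zero.} We parametrize $\lambda=\Lambda_+(\nu)$ by the slow spatial exponent $\nu$. For small $(\nu,\gamma)$, there are two independent admissible solutions of \eqref{e:evp} at $x=-\infty$. At $x=\infty$, there is one solution that decays at a rate close to $2$. The coefficients converge at rate $2$, so the gap lemma \cite{GZ,KS} also provides a solution $\rme^{\nu x}(y(\nu,\gamma)+\rmO(\rme^{-x}))$, where $y$ is the slow eigenvector and $y(0,\gamma)=(0,1)$. All four solutions can be chosen analytic in $(\nu,\gamma)$. Let $\mathcal D(\nu,\gamma)$ be their Wronskian at $x=0$.

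For $\gamma=0$, we have $\lambda=\nu^2$, and $\mathcal D$ is a product of two scalar Wronskians. The factor for $v$ has a simple zero in $\lambda$, since $\lambda=0$ is an isolated simple eigenvalue of a self-adjoint operator. The equation for $w$ is $(Sw')'=\nu^2Sw$. Its solution from $-\infty$ is $1+\rmO(\nu^2)$, and its solution from $+\infty$ satisfies $w=1+\rmO(\nu)$ and $Sw'=\nu+\rmO(\nu^2)$. The factor for $w$ thus has a simple zero in $\nu$. By Rouch\'e's theorem, $\mathcal D(\cdot,\gamma)$ has exactly three zeros in a fixed small disk for all small $\gamma$.

For $\gamma>0$, we can identify all three. The equation $\Lambda_+(\nu)=0$ has the two small roots $0$ and $\nu_0=2\gamma^2+\rmO(\gamma^4)>0$. At $\nu=0$, the solutions $(0,1)$ and $(1-S,0)$ span both the space from $-\infty$ and the space from $+\infty$, so $\mathcal D$ vanishes to at least second order. At $\nu=\nu_0$, the solution $(1-S,0)$ is admissible at $-\infty$ and decays at rate $2$ at $+\infty$, so $\mathcal D$ vanishes again. The zeros are therefore $0$, $0$, and $\nu_0$.

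Let $0<a\ll\gamma^2$. As in the proof of Lemma~\ref{l:ff}(ii), no spatial exponent lies on the line $\Re\nu=a$ when $\Re\lambda\ge0$. By continuation from $\lambda=0$, exactly one of the two slow exponents satisfies $\Re\nu<a$ for each small $\lambda$ with $\Re\lambda\ge0$. Such a $\lambda$ is an eigenvalue precisely when $\mathcal D$ vanishes at this exponent. Since $\nu_0>a$, this happens only for $\lambda=0$. As $\Lambda_+'(0)\neq0$, the function $\mathcal D$ is an Evans function for the weighted problem near $\lambda=0$, and it has a double zero in $\lambda$. The order of this zero equals the algebraic multiplicity \cite{Sa}, so Hypothesis~\ref{h:ss} holds.

Theorem~\ref{t:1d} now applies for $\mu$ slightly larger than $\gamma^2-1$ and gives a line source with $c'>0$. Theorems~\ref{t:ex} and~\ref{t:st} hold for all nearby $(D,f)$, which proves the corollary.\qed

\section{Discussion and open problems}

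Theorem~\ref{t:st} establishes, for the spirals constructed here, the planar counterpart of the spectral hypothesis under which \cite{BNSZ} proves nonlinear stability on the line. Passing to nonlinear stability requires control of the outgoing phase fronts in an unweighted norm, which we have not attempted. By \eqref{e:exp}, the spectral gap is at most of order $m^{-2}$, so one expects the basin of attraction to shrink as $m$ grows.

Our method needs a large core, and hence many arms. It would be interesting to follow these spirals to small $m$ and to find where they lose stability. It would also be interesting to verify Hypotheses~\ref{h:ff}--\ref{h:lw} in excitable media, where a line source would be a periodic array of wave tips. There $c_*'$, $s$, and $d_{1,2}$ could be computed from a problem on a single cylinder.

Finally, a source that emits to both sides cannot be closed up in the same way, since the waves sent into the disk carry a winding number and must end at a second defect. A theory of such nested defects would include the two-sided sources of \cite{BNSZ}.

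\begin{thebibliography}{99}\small

\bibitem{ABS} M.~Aguareles, I.~Baldom\'a, and T.~M-Seara. A rigorous derivation of the asymptotic wavenumber of spiral wave solutions of the complex Ginzburg--Landau equation. arXiv:2306.02191.

\bibitem{ACR} M.~Avery, P.~Carter, and B.~de Rijk. Selection of pushed pattern-forming fronts in the FitzHugh--Nagumo system. arXiv:2603.24851.

\bibitem{BNSZ} M.~Beck, T.~T. Nguyen, B.~Sandstede, and K.~Zumbrun. Nonlinear stability of source defects in oscillatory media. arXiv:1802.07676.

\bibitem{BCDL} E.~Byrnes, P.~Carter, A.~Doelman, and L.~Liu. Large amplitude radially symmetric spots and gaps in a dryland ecosystem model. arXiv:2208.13167.

\bibitem{Dai} J.-Y. Dai. Ginzburg--Landau spiral waves in circular and spherical geometries. arXiv:2010.12935.

\bibitem{GZ} R.~A. Gardner and K.~Zumbrun. The gap lemma and geometric criteria for instability of viscous shock profiles. \emph{Comm. Pure Appl. Math.} 51 (1998), 797--855.

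\bibitem{Gr} J.~M. Greenberg. Spiral waves for $\lambda$-$\omega$ systems. \emph{SIAM J. Appl. Math.} 39 (1980), 301--309.

\bibitem{Ha} P.~S. Hagan. Spiral waves in reaction-diffusion equations. \emph{SIAM J. Appl. Math.} 42 (1982), 762--786.

\bibitem{HK} V.~Hakim and A.~Karma. Theory of spiral wave dynamics in weakly excitable media: asymptotic reduction to a kinematic model and applications. \emph{Phys. Rev. E} 60 (1999), 5073--5105.

\bibitem{KS} T.~Kapitula and B.~Sandstede. Stability of bright solitary-wave solutions to perturbed nonlinear Schr\"odinger equations. \emph{Physica D} 124 (1998), 58--103.

\bibitem{KH} N.~Kopell and L.~N. Howard. Target pattern and spiral solutions to reaction-diffusion equations with more than one space dimension. \emph{Adv. Appl. Math.} 2 (1981), 417--449.

\bibitem{Kr} N.~V. Krylov. \emph{Lectures on Elliptic and Parabolic Equations in H\"older Spaces}. American Mathematical Society, 1996.

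\bibitem{PW} R.~L. Pego and H.~A. Warchall. Spectrally stable encapsulated vortices for nonlinear Schr\"odinger equations. \emph{J. Nonlinear Sci.} 12 (2002), 347--394.

\bibitem{vSH} W.~van Saarloos and P.~C. Hohenberg. Fronts, pulses, sources and sinks in generalized complex Ginzburg--Landau equations. \emph{Physica D} 56 (1992), 303--367.

\bibitem{Sa} B.~Sandstede. Stability of travelling waves. In \emph{Handbook of Dynamical Systems}, vol.~2, 983--1055. North-Holland, 2002.

\bibitem{SS04} B.~Sandstede and A.~Scheel. Defects in oscillatory media: toward a classification. \emph{SIAM J. Appl. Dyn. Syst.} 3 (2004), 1--68.

\bibitem{SS23} B.~Sandstede and A.~Scheel. Spiral waves: linear and nonlinear theory. \emph{Mem. Amer. Math. Soc.} 285 (2023); arXiv:2002.10352.

\bibitem{Sc} A.~Scheel. Bifurcation to spiral waves in reaction-diffusion systems. \emph{SIAM J. Math. Anal.} 29 (1998), 1399--1418.

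\bibitem{SZ} J.~Sj\"ostrand and M.~Zworski. Elementary linear algebra for advanced spectral problems. \emph{Ann. Inst. Fourier} 57 (2007), 2095--2141.

\end{thebibliography}

\end{document}
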